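\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{On the Banach Spaces in which It\^o's Theorem Holds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the separable Banach spaces $E$ in which every stochastic differential equation with Lipschitz coefficients is well-posed. If $T_n(E)$ is the martingale type 2 constant of $E$ for martingales of length $n$, this is the case if and only if $\sum_n n^{-1}T_n(E)^{-2}=\infty$. The condition is strictly weaker than 2-smoothability. When it fails, uniqueness in law fails for an equation with bounded Lipschitz coefficients driven by one real Brownian motion. If $E$ fails type $p$ for some $p<2$, such an equation need not have any solution. We apply the results to Zygmund spaces and to stochastic heat equations on $L^p(\R^d)$, $p<2$, and on $C_0(\R^d)$.
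\end{abstract}
\maketitle

\section{Introduction}

Much of the theory of stochastic differential equations rests on It\^o's theorem \cite{ito} that an equation with Lipschitz continuous coefficients has a unique solution. Equations with rougher coefficients are solved by approximation with Lipschitz equations, and uniqueness leads, through the martingale problem, to the strong Markov property. The deterministic counterpart, the theorem of Picard and Lindel\"of, is true in every Banach space. The proofs of It\^o's theorem, by contrast, use the geometry of the state space.

In this article, we determine the separable Banach spaces $E$ in which It\^o's theorem holds. We consider
\begin{equation}\label{eq.sde}
dX(t)=\big[AX(t)+F(X(t))\big]dt+G(X(t))\,dW_H(t),
\end{equation}
where $W_H$ is a cylindrical Wiener process on a Hilbert space $H$ and the maps $F:E\to E$ and $G:E\to\gamma(H,E)$ are Lipschitz continuous. Until the last section $A=0$. This also covers bounded $A$, which can be absorbed into $F$.

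It\^o's proof extends to 2-smoothable spaces; see Neidhardt \cite{neid}, Brze\'zniak \cite{brz} and Ondrej\'at \cite{ond}. In UMD spaces, van Neerven, Veraar and Weis \cite{nvw} proved well-posedness under a randomized Lipschitz condition, which follows from the usual one if the space has type 2. Kunze \cite{kunze} freed the abstract theory from geometric assumptions. Working with analytically weak solutions, he developed the martingale problem, the Yamada--Watanabe theorem and the strong Markov property in every separable Banach space. His results take existence and uniqueness as hypotheses, and this leaves open whether Lipschitz equations satisfy them. Recent progress on well-posedness, such as \cite{abgs,han}, lowers the regularity of the coefficients and does not address the role of the space.

It has long been known that, without type 2, bounded functions need not be stochastically integrable \cite{yor,rs}. This shows that the usual proof breaks down, but it does not decide the question: the integrand $G(X)$ is not arbitrary, as it inherits time regularity from the solution.

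The answer is expressed by the least constant $T_n(E)$ such that
\[
\E\Big\|\sum_{j=1}^n d_j\Big\|^2\le T_n(E)^2\sum_{j=1}^n\E\|d_j\|^2
\]
for all $E$-valued martingale difference sequences of length $n$. Our main result, Theorem \ref{t.main}, states that \emph{It\^o's theorem holds in $E$ if and only if}
\begin{equation}\label{eq.cond}
\sum_{n=1}^\infty\frac{1}{n\,T_n(E)^2}=\infty .
\end{equation}
The 2-smoothable spaces are those for which $T_n(E)$ is bounded, whereas \eqref{eq.cond} allows growth like $\sqrt{\log n}$. In every space which violates \eqref{eq.cond}, even uniqueness in law fails for some equation with constant $F$, bounded Lipschitz $G$ and one-dimensional noise. In Theorem \ref{t.nonex} we prove that existence can fail too, as soon as $E$ fails type $p$ for some $p<2$.

The reason for \eqref{eq.cond} is the following. If two solutions are at distance $\eps$, the difference of their diffusion coefficients has size $\eps$, and it can change direction only about $n=\eps^{-c}$ times per unit of time. It therefore needs a time of order $T_n(E)^{-2}$ to double the distance. Condition \eqref{eq.cond} says that these doubling times have an infinite sum. In this respect it resembles Osgood's criterion and its stochastic version in \cite{wy}, with the geometry of $E$ in the role of the modulus of continuity.

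Section \ref{s.type} contains the facts about $T_n(E)$ that we need; they are proved by Pisier's renorming method \cite{pisier}. In Section \ref{s.main} we fix the solution concept and state the main theorem. Sufficiency of \eqref{eq.cond} is proved in Section \ref{s.pos}. The stochastic integral used there is built by dyadic telescoping, as in L\^e's stochastic sewing lemma for Banach spaces \cite{le}. Necessity is proved in Section \ref{s.uniq}. The difficulty is to realize a badly behaved martingale, about which nothing else is known, by a Lipschitz function of the present state. Section \ref{s.ex} treats non-existence. It has a deterministic analogue in Godunov's theorem \cite{god} that Peano's theorem fails in infinite dimensions, where, however, the vector field cannot be Lipschitz.

Applications are given in Section \ref{s.appl}. It\^o's theorem holds in the Zygmund space $L^2(\log L)^{-a}$ precisely for $a\le 1$, although none of these spaces with $a>0$ has type 2. On $L^p(\R^d)$ with $1\le p<2$ and on $C_0(\R^d)$, a stochastic heat equation with globally Lipschitz coefficients can have several solutions or none. In particular, the randomized Lipschitz condition of \cite{nvw} cannot be replaced with the usual one.

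\section{Martingale type constants}\label{s.type}

All Banach spaces are real, separable and nonzero. We write $\|\cdot\|_2$ for the norm of $L^2(\Omega)$, scalar or vector valued. By $(r_j)$ and $(\gamma_j)$ we denote independent random signs and independent standard Gaussian variables.

The sequence $T_n=T_n(E)$ is nondecreasing and satisfies $1=T_1\le T_n\le\sqrt n$. Grouping the differences into blocks gives $T_{nm}\le T_nT_m$. By Cauchy condensation, \eqref{eq.cond} is equivalent with each of
\begin{equation}\label{eq.condensed}
\sum_m T_{2^m}^{-2}=\infty\qquad\text{and}\qquad\sum_k 2^k\,T_{2^{2^k}}^{-2}=\infty .
\end{equation}

\begin{defn}
A \emph{strategy} of length $n$ is a family of maps $v_j$, $1\le j\le n$, from $\{-1,1\}^{j-1}$ to the closed unit ball of $E$. We put
\[
S_n:=\sup\ n^{-1/2}\,\E\Big\|\sum_{j=1}^n r_jv_j(r_1,\dots,r_{j-1})\Big\|,
\]
the supremum being taken over all strategies.
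\end{defn}

Clearly $S_n\le T_n$, and $S_n\ge 1/2$ by Khintchine's inequality.

\begin{lem}\label{l.renorm}
There is a universal constant $C$ with the following property. For every $n$ there is a norm $|\cdot|$ on $E$ with $\frac12\|x\|\le|x|\le\|x\|$ such that
\begin{equation}\label{eq.smooth}
\E|x+d|^2\le(1+C/n)|x|^2+CS_n^2\,\E\|d\|^2
\end{equation}
for all $x\in E$ and all centered $d\in L^2(\Omega;E)$. Consequently, $T_n^2\le 4Ce^CS_n^2$.
\end{lem}

\begin{proof}
Put $\lambda:=2S_n\ge1$. For $0\le j\le n$ let $V_j(x)$ be the supremum of $\E\|x+n^{-1/2}\sum_{i\le j}r_iv_i\|$ over all strategies. The function $V_j$ is even, convex and 1-Lipschitz, and $\|x\|\le V_j(x)\le\|x\|+\lambda$. Conditioning on the first step, we see that $V_j(x+y)+V_j(x-y)\le2V_{j+1}(x)$ if $\|y\|\le n^{-1/2}$. Hence $V:=n^{-1}\sum_{j<n}V_j$ satisfies
\[
V(x+y)+V(x-y)-2V(x)\le 2\lambda/n\qquad\text{for }\|y\|\le n^{-1/2}.
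\]
A second difference with step $y$ is a sum of $m^2$ second differences with step $y/m$. We take $m=\lceil\sqrt n\|y\|\rceil$ and put $f(x):=V(\lambda x)/\lambda$. Then $\|x\|\le f(x)\le\|x\|+1$ and, for all $x,y$,
\begin{equation}\label{eq.second}
f(x+y)+f(x-y)-2f(x)\le4(\lambda^2\|y\|^2+1/n).
\end{equation}

Let $|\cdot|$ be the Minkowski functional of $\{f\le2\}$, so that $\frac12\|x\|\le|x|\le\|x\|$. As $f$ is convex and $f(0)\le1$, the inequality $f(z)\le2+\beta$ with $\beta\ge0$ implies $|z|\le1+\beta$.

Let $|x|=1$, so that $f(x)=2$, and let $x^*$ be a subgradient of $f$ at $x$. Then $\|x^*\|\le1$ and $\dual{x}{x^*}\ge f(x)-f(0)\ge1$. For $z\in\ker x^*$ we have $f(x-z)\ge2$, so \eqref{eq.second} yields
\[
|x+z|\le1+4(\lambda^2\|z\|^2+1/n).
\]
Write an arbitrary $y$ as $\alpha(y)x+z$ with $\alpha(y):=\dual{y}{x^*}/\dual{x}{x^*}$. Then $z\in\ker x^*$, $|\alpha(y)|\le\|y\|$ and $\|z\|\le3\|y\|$. If $\lambda\|y\|\le1/2$, we apply the last estimate to $z/(1+\alpha(y))$ and obtain
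\[
|x+y|\le(1+\alpha(y))\big(1+144\lambda^2\|y\|^2+4/n\big).
\]
Squaring gives, with a universal constant $C_1\ge9$,
\[
|x+y|^2\le1+2\alpha(y)+C_1(\lambda^2\|y\|^2+1/n).
\]
If $\lambda\|y\|>1/2$, the same inequality follows from $|x+y|\le1+\|y\|$. Since $\alpha$ is linear, \eqref{eq.smooth} follows for $|x|=1$, and for all $x$ by homogeneity. The last assertion is obtained by applying \eqref{eq.smooth} conditionally to the $n$ increments of a martingale.
\end{proof}

\begin{cor}\label{c.gauss}
There is a universal $c_0\in(0,1)$ such that for every $n$ some strategy satisfies
\[
\P\Big(\Big\|\sum_{j=1}^n\gamma_jv_j(\sgn\gamma_1,\dots,\sgn\gamma_{j-1})\Big\|\ge c_0T_n\sqrt n\Big)\ge c_0 .
\]
\end{cor}

\begin{proof}
Take a strategy which attains half the supremum $S_n$, and let $\Sigma$ be the Gaussian sum above. Conditioning on the signs and using Lemma \ref{l.renorm}, we find $\E\|\Sigma\|\ge\sqrt{2/\pi}\,S_n\sqrt n/2\ge cT_n\sqrt n$ with a universal $c>0$. Also $\E\|\Sigma\|^2\le nT_n^2$. Now apply the Paley--Zygmund inequality.
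\end{proof}

\begin{cor}\label{c.cotype}
Assume \eqref{eq.cond}.
\begin{enumerate}
\item For every $\eta>0$ there is a constant $C_\eta$ with $T_n\le C_\eta n^\eta$ for all $n$.
\item There are $q\in[2,\infty)$ and $C$ such that $\sum_j\E\|d_j\|^q\le C\,\E\|\sum_jd_j\|^q$ for all finite martingale difference sequences in $L^q(\Omega;E)$.
\end{enumerate}
\end{cor}

\begin{proof}
By \eqref{eq.cond}, $T_N\le N^\eta$ for some $N\ge2$. Submultiplicativity gives $T_n\le(Nn)^\eta$, which is (1).

For (2), let $t:=(T_n\sqrt n)^{-1}$ and $|x|=|y|=1$. By \eqref{eq.smooth} with $d=r_1ty$,
\[
\tfrac12\big(|x+ty|^2+|x-ty|^2\big)\le1+5Ct\,T_n/\sqrt n .
\]
By (1), we can fix $n$ so that the right-hand side is at most $1+t$. If both $|x\pm y|\ge2-t/2$, then $|x\pm ty|\ge1+t/2$, a contradiction. Thus $(E,|\cdot|)$ is uniformly non-square. Such spaces are superreflexive by James \cite{james}, and every superreflexive space satisfies (2) by Pisier \cite{pisier}.
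\end{proof}

\section{Stochastic differential equations and the main result}\label{s.main}

Let $H$ be a separable Hilbert space with orthonormal basis $(h_k)$. Recall that $\gamma(H,E)$ consists of the bounded operators $R:H\to E$ for which $\sum_k\gamma_kRh_k$ converges in $L^2(\Omega;E)$. Its norm is $\|R\|_\gamma:=\|\sum_k\gamma_kRh_k\|_2$. If $H=\R$, then $\gamma(H,E)=E$ and the noise is a real Brownian motion, which we denote by $w$.

\begin{hyp}\label{hyp}
The maps $F:E\to E$ and $G:E\to\gamma(H,E)$ are Lipschitz continuous.
\end{hyp}

Following \cite{kunze}, we refer to \eqref{eq.sde} as equation $[A,F,G]$ and use a solution concept which needs no $E$-valued stochastic integral.

\begin{defn}
Let $A$ generate a strongly continuous semigroup on $E$. A \emph{weak solution} of $[A,F,G]$ consists of a filtered probability space satisfying the usual conditions, a cylindrical Wiener process $W_H$ with respect to its filtration $(\cF_t)$, and a continuous, adapted, $E$-valued process $X$ such that, for all $x^*\in D(A^*)$ and $t\ge0$, almost surely
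\[
\dual{X_t}{x^*}=\dual{X_0}{x^*}+\int_0^t\big[\dual{X_s}{A^*x^*}+\dual{F(X_s)}{x^*}\big]ds+\int_0^tG(X_s)^*x^*\,dW_H(s).
\]
It is \emph{strong} if $X$ is adapted to the augmented filtration generated by $X_0$ and $W_H$. \emph{Pathwise uniqueness} means that two weak solutions with the same filtered space, noise and initial value are indistinguishable. \emph{Uniqueness in law} means that the law of $X_0$ determines the law of $X$.
\end{defn}

We use the following results from \cite{kunze}, which hold in every separable Banach space.

\begin{prop}\label{p.kunze}
Assume Hypothesis \ref{hyp}.
\begin{enumerate}
\item \textup{(Theorem 3.6 and Lemma 4.3.)} Let $X^K$ be a weak solution of $[0,F,G_K]$, where the maps $G_K$ are continuous, uniformly bounded and converge uniformly to $G$. If the laws of the $X^K$ are tight on $C([0,\infty);E)$, then each accumulation point is the law of a weak solution of $[0,F,G]$.
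\item \textup{(Theorem 5.3.)} Pathwise uniqueness implies uniqueness in law.
\item \textup{(Theorem 4.2.)} If for every $x\in E$ a weak solution starting at $x$ exists and its law is unique, then all weak solutions are strong Markov processes with a common transition semigroup.
\end{enumerate}
\end{prop}

\begin{thm}\label{t.main}
For a separable Banach space $E$, the following are equivalent.
\begin{enumerate}
\item $\sum_{n\ge1}n^{-1}T_n(E)^{-2}=\infty$.
\item For every $H$ and all $F,G$ satisfying Hypothesis \ref{hyp}, equation $[0,F,G]$ has a strong solution for every initial value $x\in E$, and pathwise uniqueness holds.
\item Pathwise uniqueness holds for $[0,F,G]$ whenever $H=\R$, $F$ is constant and $G$ is bounded and Lipschitz continuous.
\item Uniqueness in law holds for all equations as in \textup{(3)}.
\end{enumerate}
In this case, the solutions in \textup{(2)} are strong Markov processes.
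\end{thm}

The implication (1) $\Rightarrow$ (2) is Theorem \ref{t.pos}, and (2) $\Rightarrow$ (3) is trivial. The implication (3) $\Rightarrow$ (4) and the last assertion follow from Proposition \ref{p.kunze}. Finally, (4) $\Rightarrow$ (1) is Theorem \ref{t.nonuniq} with $E_1=E$.

We end this section with two devices which are used in both counterexamples.

\begin{rem}\label{r.clock}
A constant drift serves as a clock. Let $E_1$ be an infinite-dimensional closed subspace of $E$. Pick $u\in E_1$ and $u^*\in E^*$ with $\dual{u}{u^*}=1$, and put $E_0:=E_1\cap\ker u^*$. As $E_1=\R u\oplus E_0$, the two spaces have the same Rademacher types, and $T_n(E_0)$ is comparable to $T_n(E_1)$. Given a bounded Lipschitz map $\Gamma:\R\times E\to E_0$, put
\[
G(x):=\Gamma\big(\dual{x}{u^*},\,x-\dual{x}{u^*}u\big).
\]
Then $X$ is a weak solution of
\begin{equation}\label{eq.time}
dX_t=\Gamma(t,X_t)\,dw_t
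\end{equation}
with $X_0\in E_0$ if and only if $tu+X_t$ is a weak solution of $[0,u,G]$ starting in $E_0$. It thus suffices to construct counterexamples of the form \eqref{eq.time}.
\end{rem}

Second, for an interval $J=[s,s+\delta]$ we put
\[
\psi_J(t):=\sqrt2\,\sin\big(\pi(t-s)/\delta\big)\one_J(t),\qquad\gamma_J:=\delta^{-1/2}\int_J\psi_J\,dw .
\]
The function $\psi_J$ vanishes at the endpoints of $J$ and has Lipschitz constant at most $5/\delta$. The variable $\gamma_J$ is standard Gaussian and independent of $\cF_s$.

\section{Stochastic integration and well-posed equations}\label{s.pos}

In this section we assume \eqref{eq.cond}. We write $\|\Phi\|_{s,t}$ for the norm of $\Phi$ in $L^2(\Omega\times(s,t);\gamma(H,E))$.

Let $\Psi$ be an adapted step process with at most $n$ steps in $[s,t]$ and $\|\Psi\|_{s,t}<\infty$. Its stochastic integral is a continuous $E$-valued martingale. The increment over a step of length $\delta$ with value $R$ has second moment $\delta\,\E\|R\|_\gamma^2$. By Doob's inequality and the definition of $T_n$,
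\begin{equation}\label{eq.step}
\Big\|\sup_{r\in[s,t]}\Big\|\int_s^r\Psi\,dW_H\Big\|\,\Big\|_2\le2T_n\|\Psi\|_{s,t}.
\end{equation}
For a process $\Phi$ on $[a,b]$, let $\Phi^{(m)}$ be the step process obtained by dividing $[a,b]$ into $2^m$ equal intervals and freezing $\Phi$ at their left endpoints.

\begin{lem}\label{l.int}
Let $\Phi$ be progressive with $\|\Phi\|_{a,b}<\infty$. Suppose that, for some $K$ and $\beta>0$, we have $\|\Phi-\Phi^{(m)}\|_{a,b}\le K2^{-\beta m}$ for all $m\ge0$. Then there is a continuous $E$-valued martingale $I$ with $\dual{I_t}{x^*}=\int_a^t\Phi^*x^*\,dW_H$ for all $x^*\in E^*$. For $a\le s\le t\le b$ and $m\ge0$,
\begin{equation}\label{eq.int}
\Big\|\sup_{r\in[s,t]}\|I_r-I_s\|\,\Big\|_2\le2T_{2^m}\|\Phi\|_{s,t}+CK2^{-\beta m/2},
\end{equation}
where $C$ depends only on $E$ and $\beta$.
\end{lem}

\begin{proof}
The process $\Phi^{(l+1)}-\Phi^{(l)}$ has $2^{l+1}$ steps and norm at most $2K2^{-\beta l}$. By \eqref{eq.step} and Corollary \ref{c.cotype}(1), its integral has norm at most $CK2^{-\beta l/2}$ in $L^2(\Omega;C([a,b];E))$. So the integrals of the $\Phi^{(l)}$ converge in this space. The scalar It\^o isometry identifies $\dual{I}{x^*}$ for the limit $I$. To get \eqref{eq.int}, apply \eqref{eq.step} to $\Phi^{(m)}$, use $\|\Phi^{(m)}\|_{s,t}\le\|\Phi\|_{s,t}+K2^{-\beta m}$, and add the terms with $l\ge m$.
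\end{proof}

As $E$ is separable, $I$ is determined by the processes $\dual{I}{x^*}$. We denote it by $\int\Phi\,dW_H$. In particular, the integrals constructed on different intervals are consistent.

\begin{lem}\label{l.osgood}
Let $v:[0,t_0]\to[0,\infty)$ be continuous and nondecreasing with $v(0)=0$. Suppose that there are $C,\rho>0$ such that, for all $s\le t$ and all $m$,
\begin{equation}\label{eq.osgood}
v(t)\le v(s)+CT_{2^m}\sqrt{t-s}\;v(t)+C2^{-\rho m}.
\end{equation}
Then $v\equiv0$.
\end{lem}

\begin{proof}
Otherwise, put $\kappa:=2C/(1-2^{-\rho})$. For all large $m$ there is an $s_m$ with $v(s_m)=\kappa2^{-\rho m}$, and $s_{m+1}<s_m$. Since $v(s_m)-v(s_{m+1})=2C2^{-\rho m}$, \eqref{eq.osgood} gives $1\le\kappa T_{2^m}\sqrt{s_m-s_{m+1}}$. Hence $\sum_mT_{2^m}^{-2}<\infty$, contradicting \eqref{eq.condensed}.
\end{proof}

\begin{thm}\label{t.pos}
Assume \eqref{eq.cond} and Hypothesis \ref{hyp}. Then pathwise uniqueness holds for $[0,F,G]$, and there is a strong solution for every initial value $\xi\in L^2(\Omega,\cF_0;E)$.
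\end{thm}

\begin{proof}
Let $L$ be a Lipschitz constant for $F$ and $G$ which also bounds $\|F(0)\|$ and $\|G(0)\|_\gamma$.

\emph{Step 1: Existence.} For a process on $[0,t_0]$, $t_0\le1$, put
\[
[X]:=\sup_{s<t}\ (t-s)^{-1/2}\|X_t-X_s\|_2 .
\]
We define the Picard iterates by $X^0:\equiv\xi$ and
\[
X^{n+1}_t:=\xi+\int_0^tF(X^n_s)\,ds+\int_0^tG(X^n_s)\,dW_H(s).
\]
Suppose that $[X^n]\le K$. On each interval $[s,t]$, Lemma \ref{l.int} applies to $G(X^n)$ with $\beta=1/2$ and the constant $LK(t-s)$. So $X^{n+1}$ is well defined, and \eqref{eq.int} with $m=0$ gives
\[
[X^{n+1}]\le3L\big(1+\|\xi\|_2+K\sqrt{t_0}\big)+CLK\sqrt{t_0}.
\]
We put $K:=6L(1+\|\xi\|_2)$ and choose $t_0$ with $(3+C)L\sqrt{t_0}\le1/2$. Then $[X^n]\le K$ for all $n$. Note that $t_0$ does not depend on $\xi$.

Let $v_{n,l}(t):=\sup_{r\le t}\|X^n_r-X^l_r\|_2$. Applying Lemma \ref{l.int} on $[0,t_0]$ to $G(X^n)-G(X^l)$, we find a constant $C'$, independent of $n,l,m$, with
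\[
v_{n+1,l+1}(t)\le v_{n+1,l+1}(s)+3LT_{2^m}\sqrt{t-s}\;v_{n,l}(t)+C'2^{-m/4}.
\]
The function $v:=\limsup_{n,l\to\infty}v_{n,l}$ is continuous because $[X^n]\le K$, and it satisfies \eqref{eq.osgood}. By Lemma \ref{l.osgood}, $v\equiv0$. Using \eqref{eq.int} once more, and letting first $n,l\to\infty$ and then $m\to\infty$, we see that $(X^n)$ converges in $L^2(\Omega;C([0,t_0];E))$. The limit is a strong solution on $[0,t_0]$. Repeating the construction on $[t_0,2t_0]$, and so on, we obtain a global one.

\emph{Step 2: Uniqueness.} Let $X,X'$ be weak solutions with the same noise and initial value. It suffices to consider the time interval $[0,1]$. A priori these processes are merely continuous, so we first show that they have some time regularity.

Fix $R>0$ and let $\tau$ be the first time at which $\|X_t\|\vee\|X'_t\|\ge R$. Then
\[
M_t:=X_{t\wedge\tau}-X_0-\int_0^{t\wedge\tau}F(X_s)\,ds
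\]
is a bounded $E$-valued martingale. Let $\Delta_j$ be its increments over the dyadic intervals of length $2^{-m}$, and let $[s]$ be the left endpoint of the interval containing $s$. By Jensen's and H\"older's inequalities and Corollary \ref{c.cotype}(2),
\[
\int_0^1\E\|M_s-M_{[s]}\|^2\,ds\le2^{-m}\sum_j\E\|\Delta_j\|^2\le\Big(2^{-m}\sum_j\E\|\Delta_j\|^q\Big)^{2/q}\le C2^{-2m/q}.
\]
As the drift is bounded before $\tau$, the same estimate holds for $X_{\cdot\wedge\tau}$, and likewise for $X'_{\cdot\wedge\tau}$.

The process $\Phi_s:=\one_{\{s<\tau\}}(G(X_s)-G(X'_s))$ is bounded, and the indicator jumps in at most one dyadic interval. Hence $\|\Phi-\Phi^{(m)}\|_{0,1}\le C2^{-m/q}$ and Lemma \ref{l.int} applies. Testing against functionals, we see that
\[
X_{t\wedge\tau}-X'_{t\wedge\tau}=\int_0^{t\wedge\tau}\big(F(X_s)-F(X'_s)\big)ds+\int_0^t\Phi\,dW_H .
\]
By \eqref{eq.int}, the continuous function $v(t):=\sup_{r\le t}\|X_{r\wedge\tau}-X'_{r\wedge\tau}\|_2$ satisfies \eqref{eq.osgood} with $\rho=1/(2q)$. Thus $v\equiv0$, and it remains to let $R\to\infty$.
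\end{proof}

\section{Failure of uniqueness in law}\label{s.uniq}

\begin{thm}\label{t.nonuniq}
Let $E_1$ be a closed subspace of $E$ with $\sum_nn^{-1}T_n(E_1)^{-2}<\infty$. Then there are $u\in E_1$ and a bounded Lipschitz map $G:E\to E_1$ such that $[0,u,G]$, with $H=\R$, has two weak solutions which start at $0$ and have different laws.
\end{thm}

The space $E_1$ is infinite-dimensional, since its constants $T_n$ are unbounded. We take $E_0$ as in Remark \ref{r.clock}, write $T_n:=T_n(E_0)$, and work with \eqref{eq.time}.

We first construct a path dependent equation which amplifies a small initial value at an exponential rate of order $T_n^2$. We then remove the path dependence by recording the noise in further coordinates of the state, and we chain infinitely many such amplifiers together.

\subsection{An amplifier}\label{ss.amp}
By a \emph{smooth seminorm} we mean a function
\[
\nu(x)=\Big(\frac1I\sum_{i=1}^I\dual{x}{x_i^*}^{2m}\Big)^{1/(2m)},\qquad\|x_i^*\|\le1 .
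\]
It satisfies $\nu\le\|\cdot\|$, is smooth on $\{\nu>0\}$, and its kernel has finite codimension. We say that $\nu$ \emph{norms} a subspace $U$ if $\nu\ge\frac12\|\cdot\|$ on $U$. Every finite-dimensional $U$ is normed by some smooth seminorm: choose the $x_i^*$ with $\max_i|\dual{y}{x_i^*}|\ge\frac34\|y\|$ on $U$, and take $m$ large.

Fix integers $n,N\ge1$ and $\eps\in(0,1/8]$. Let $(v_i)$ be a strategy in $E_0$ as in Corollary \ref{c.gauss}, and let $U$ be the finite-dimensional span of its values. We put
\[
h:=(12/c_0)^2\,T_n^{-2},\qquad\delta:=h/n,\qquad\phi(r):=\min\{r,(2\eps-r)^+\}.
\]
Divide $[0,Nh]$ into $N$ \emph{rounds} of length $h$, and each round into $n$ \emph{steps} of length $\delta$. If $J$ is the $i$-th step of a round and $J_1,\dots,J_{i-1}$ are the earlier steps of that round, we set
\[
g(t):=\psi_J(t)\,v_i(\sgn\gamma_{J_1},\dots,\sgn\gamma_{J_{i-1}})\qquad\text{for }t\in J .
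\]

\begin{lem}\label{l.amp}
There is a universal constant $b\ge1$ with the following property. Let $\nu$ be a smooth seminorm which norms $U$, let $N\ge b\log(1/\eps)$, and let $Y$ solve
\begin{equation}\label{eq.amp}
dY_t=\phi(\nu(Y_t))\,g(t)\,dw_t .
\end{equation}
Then, on the event $\{\eps^2/8\le\nu(Y_0)\le\eps\}$,
\[
\P\big(\nu(Y_{Nh})<\eps/2\,\big|\,\cF_0\big)\le b\big(Nh+e^{-N/b}\big).
\]
\end{lem}

\begin{proof}
The increments of $Y$ lie in $U$, so \eqref{eq.amp} is a finite-dimensional Lipschitz equation. We argue conditionally on $\cF_0$. Fix a universal $\theta\in(0,1/2)$ with $(12\theta/c_0)^2/49\le c_0/2$.

\emph{Step 1: $\nu(Y)$ hardly decreases.} Since $\nu$ is convex, It\^o's formula gives
\[
\log\nu(Y_t)=\log\nu(Y_0)+\Xi_t+A_t ,\qquad\Xi:=M-\tfrac12[M],
\]
where $A$ is nondecreasing and
\[
M_t=\int_0^t\frac{\phi(\nu(Y_s))}{\nu(Y_s)}\,D\nu(Y_s)g(s)\,dw_s .
\]
The integrand of $M$ is bounded by $\sqrt2$. The formula holds up to the first zero of $\nu(Y)$ and shows that there is no such zero. Let $\Omega_0$ be the event that the oscillation of $\Xi$ on $[0,Nh]$ is at most $\theta/4$. By Doob's inequality, $\P(\Omega_0^c)\le CNh$ with a universal $C$.

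Let $\sigma$ be the first time at which $\nu(Y)\ge\eps$. On $\Omega_0\cap\{\sigma\le Nh\}$ we have $\nu(Y_{Nh})\ge\eps e^{-\theta/4}\ge\eps/2$. It remains to estimate the probability of $\Omega_0\cap\{\sigma>Nh\}$.

\emph{Step 2: $\nu(Y)$ moves in a fixed proportion of the rounds.} Consider a round $[s,s+h]$. Let $\rho$ be the first $t\ge s$ with $|\nu(Y_t)/\nu(Y_s)-1|\ge\theta$. We call the round \emph{successful} if $\sigma\wedge\rho\le s+h$, and we claim that this has probability at least $c_0/2$ given $\cF_s$. Put
\[
\Delta:=\int_s^{s+h}g\,dw,\qquad D:=\int_s^{s+h}\one_{\{t<\rho\}}\Big(\frac{\nu(Y_t)}{\nu(Y_s)}-1\Big)g(t)\,dw_t .
\]
If the round is not successful, then $Y_{s+h}-Y_s=\nu(Y_s)(\Delta+D)$. As $\Delta+D\in U$, it follows that
\[
\|\Delta+D\|\le2\nu(\Delta+D)\le2(2+\theta)\le5 .
\]
On the other hand, $\Delta$ is independent of $\cF_s$ and $c_0T_n\sqrt h=12$, so Corollary \ref{c.gauss} gives $\P(\|\Delta\|\ge12\,|\,\cF_s)\ge c_0$. The direction of $g$ is constant on each step and known at its beginning. Thus $D$ is a sum of $n$ martingale differences in $E_0$, each with conditional second moment at most $\theta^2\delta$. Therefore
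\[
\E(\|D\|^2\,|\,\cF_s)\le T_n^2\theta^2h=(12\theta/c_0)^2,
\]
and $\P(\|D\|\ge7\,|\,\cF_s)\le c_0/2$. This proves the claim.

\emph{Step 3.} Let $S$ be the number of successful rounds. By Step 2 and Azuma's inequality, $\P(S\le c_0N/4)\le\exp(-c_0^2N/32)$. On $\Omega_0\cap\{\sigma>Nh\}$, the process $\log\nu(Y)$ changes by at least $\theta/2$ within each successful round. As $\Xi$ changes by at most $\theta/4$, the process $A$ increases by at least $\theta/4$ in such a round. Hence, on this event,
\[
(S-1)\theta/4\le\log\nu(Y_{Nh})-\log\nu(Y_0)\le\log(8/\eps).
\]
If $b$ is large enough, this implies $S\le c_0N/4$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{t.nonuniq}}
\emph{Step 1: The stages.} For $k\ge1$ we use the objects of Section \ref{ss.amp} with the parameters
\[
n_k:=2^{2^k},\qquad\eps_k:=n_k^{-6},\qquad N_k:=\lceil b\log(1/\eps_k)\rceil .
\]
We denote them by $h_k,\delta_k,\phi_k,U_k$ and $v^k_i$. Note that $\eps_{k+1}=\eps_k^2$, and that $\delta_k\ge n_k^{-2}$ because $T_n^2\le n$. As $N_k$ is of order $2^k$, the assumption and \eqref{eq.condensed} yield $\sum_kN_kh_k<\infty$. We can thus fix $k_0\ge2$ such that
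\[
\sum_{k\ge k_0}\pi_k\le\frac12,\qquad\text{where }\pi_k:=b\big(N_kh_k+e^{-N_k/b}\big)+2N_k/n_k .
\]
Put $t_k:=\sum_{l>k}N_lh_l$ and $t_*:=t_{k_0-1}$. For $k\ge k_0$ we call $[t_k,t_{k-1}]$ \emph{stage} $k$, and divide it into $N_k$ rounds of $n_k$ steps each. Thus stages with larger index come earlier, and they accumulate at time $0$.

Let $\nu_k$ be a smooth seminorm which norms $U_k+U_{k+1}$. For every step $J$ we choose unit vectors $e_J\in E_0$ and $e_J^*\in E^*$ such that, whenever $J$ belongs to a stage $l\ge k$ and $J'$ belongs to stage $k$,
\begin{equation}\label{eq.memory}
\nu_k(e_J)=0,\qquad\dual{e_J}{e_{J'}^*}=\one_{\{J=J'\}}.
\end{equation}
This is done by induction on $l$. The conditions coming from $\nu_k$, $k\le l$, and from the functionals of the stages $k<l$ define a subspace of finite codimension in $E_0$. In it we pick a subspace of dimension $N_ln_l$ with an Auerbach basis, and we extend the coordinate functionals by the Hahn--Banach theorem.

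\emph{Step 2: The coefficient.} For a step $J$ of stage $k$ let $z_J(x):=\delta_k^{-3/2}\dual{x}{e_J^*}$. If $J$ is the $i$-th step of its round, with earlier steps $J_1,\dots,J_{i-1}$, we put
\[
V_J(x):=v^k_i\big(\sgn z_{J_1}(x),\dots,\sgn z_{J_{i-1}}(x)\big)\cdot\min\big\{1,\,n_k^2|z_{J_1}(x)|,\dots,n_k^2|z_{J_{i-1}}(x)|\big\}.
\]
The minimum vanishes wherever a sign changes. Hence $\|V_J\|\le1$, and $V_J$ is Lipschitz with constant at most $n_k^2\delta_k^{-3/2}\le n_k^5$. We define
\[
\Gamma(t,x):=\psi_J(t)\big[\delta_ke_J+\phi_k(\nu_k(x))V_J(x)\big]\qquad\text{for }t\in J,
\]
and $\Gamma(t,x):=0$ for $t\notin(0,t_*)$. The bracket has norm at most $\delta_k+\eps_k\le2\delta_k$, and its Lipschitz constant is at most $1+\eps_kn_k^5\le2$. Moreover, $\Gamma$ vanishes at the endpoints of all steps, and $\delta_k\to0$. It follows that $\Gamma:\R\times E\to E_0$ is bounded and Lipschitz continuous.

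\emph{Step 3: The first solution.} Put
\[
Z_t:=\sum_{k\ge k_0}\ \sum_{J\text{ in stage }k}\delta_k\,e_J\int_0^t\psi_J\,dw .
\]
The series converges absolutely in $L^1(\Omega;C([0,t_*];E))$, since the terms of stage $k$ contribute at most $2N_kn_k\delta_k^{3/2}\le2N_kh_k$. By \eqref{eq.memory}, $\nu_k(Z_t)=0$ for $t\le t_{k-1}$. Hence $Z$ solves \eqref{eq.time} with $Z_0=0$, and $\nu_{k_0}(Z_{t_*})=0$.

\emph{Step 4: Solutions which start from a small seed.} For $K\ge k_0$ let $\Gamma_K(t,x):=\one_{\{t\ge t_K\}}\Gamma(t,x)$, and pick $y_K\in U_K$ with $\|y_K\|=\eps_K^2$. The map $\Gamma_K$ is Lipschitz and its range spans a finite-dimensional space. So \eqref{eq.time} with coefficient $\Gamma_K$ has a unique solution $X^K$ starting at $y_K$. We write
\[
X^K_t=Z_t-Z_{t\wedge t_K}+Y_t .
\]
In a step $J$ of stage $k\le K$ we then have $\nu_k(X^K_t)=\nu_k(Y_t)$ and
\begin{equation}\label{eq.y}
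dY_t=\phi_k(\nu_k(Y_t))\,\psi_J(t)V_J(X^K_t)\,dw_t .
\end{equation}
We claim that, almost surely,
\begin{equation}\label{eq.bound}
\|Y_{t_k}\|\le9\eps_k^2,\qquad\|Y_t\|\le9\eps_k\quad\text{for }t\in[t_k,t_{k-1}].
\end{equation}
Suppose the first bound holds, as it does for $k=K$. Then $\nu_k(Y_{t_k})\le\eps_k$. Since $\phi_k(2\eps_k)=0$, pathwise uniqueness for \eqref{eq.y} shows that $\nu_k(Y)\le2\eps_k$ throughout the stage. As $Y_t-Y_{t_k}\in U_k$, we get $\|Y_t-Y_{t_k}\|\le6\eps_k$. This gives the second bound, and with it the first bound for $k-1$.

Let $J'$ be a step of stage $k$ and let $t$ be a later time in that stage. By \eqref{eq.memory} and \eqref{eq.bound},
\[
|z_{J'}(X^K_t)-\gamma_{J'}|=|z_{J'}(Y_t)|\le9\eps_kn_k^3\le n_k^{-2}.
\]
Thus, up to the end of the first step with $|\gamma_{J'}|<2n_k^{-2}$, the process $\psi_J(t)V_J(X^K_t)$ is exactly the integrand $g(t)$ of Section \ref{ss.amp}. The probability that stage $k$ contains such a step is at most $2N_k/n_k$. Outside this event, $Y$ coincides in stage $k$ with the solution of \eqref{eq.amp} starting from $Y_{t_k}$. Consider the events
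\[
B_k:=\{\nu_k(Y_{t_k})\ge\eps_k^2/8\},\qquad B_k':=\{\nu_k(Y_{t_{k-1}})\ge\eps_k/2\}.
\]
Lemma \ref{l.amp} yields $\P(B_k\setminus B_k')\le\pi_k$. For $k>k_0$ the seminorm $\nu_{k-1}$ norms $U_k$. So on $B_k'$ we have, by \eqref{eq.bound},
\[
\nu_{k-1}(Y_{t_{k-1}})\ge\tfrac12\|Y_{t_{k-1}}-Y_{t_k}\|-\|Y_{t_k}\|\ge\tfrac14\eps_k-14\eps_k^2\ge\eps_{k-1}^2/8 .
\]
Hence $B_k'\subset B_{k-1}$. Since $B_K$ has probability one, we conclude that
\begin{equation}\label{eq.large}
\P\big(\nu_{k_0}(X^K_{t_*})\ge\eps_{k_0}/2\big)\ge1/2\qquad\text{for all }K\ge k_0 .
\end{equation}

\emph{Step 5: The second solution.} By \eqref{eq.bound} and Step 3, $\E\sup_{t\le t_k}\|X^K_t\|$ tends to $0$ as $k\to\infty$, uniformly in $K\ge k$. For fixed $k$, the processes $X^K_t-X^K_{t\wedge t_k}$ are stochastic integrals of uniformly bounded integrands in a fixed finite-dimensional space, so their laws are tight. Consequently, the laws of the $X^K$ are tight on $C([0,\infty);E)$.

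Moreover, $\Gamma_K\to\Gamma$ uniformly and $y_K\to0$. By Remark \ref{r.clock} and Proposition \ref{p.kunze}(1), an accumulation point is the law of a weak solution $X$ of \eqref{eq.time} with $X_0=0$. The event in \eqref{eq.large} is closed, so $\nu_{k_0}(X_{t_*})\ge\eps_{k_0}/2$ with probability at least $1/2$. Thus $X$ and $Z$ have different laws. \qed

\section{Failure of existence}\label{s.ex}

If $E$ fails some Rademacher type $p<2$, a single round with deterministic directions amplifies strongly enough, and infinitely many disjoint amplifiers are available at each stage. We use them to build an equation whose solution would have to carry a counter which has already been increased infinitely often.

\begin{thm}\label{t.nonex}
Let $E_1$ be a closed subspace of $E$ which fails type $p$ for some $p<2$. Then there are $u\in E_1$ and a bounded Lipschitz map $G:E\to E_1$ such that $[0,u,G]$, with $H=\R$, has no weak solution starting at $0$.
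\end{thm}

\begin{proof}
\emph{Step 1: The subspaces.} Let $E_0$ be as in Remark \ref{r.clock}, and now let $p\in[1,2)$ be the supremum of its types. Every subspace of finite codimension in $E_0$ has the same supremum. By the Maurey--Pisier theorem \cite{mp}, it therefore contains 2-isomorphic copies of $\ell_p^n$ for all $n$. Fix an integer $c$ with $c(1/p-1/2)\ge1$, so that $c\ge2$, and put
\[
n_k:=2^{ck},\qquad\delta_k:=2^{-k}/n_k,\qquad\sigma_k:=k^2\delta_{k-1}.
\]
By Mazur's construction (see \cite[Lemma 1.a.6]{lt}) we can successively choose subspaces $U_{k,i}\subset E_0$, for $k\ge2$ and $i\ge0$, with the following properties.
\begin{itemize}
\item They form a finite-dimensional decomposition of their closed span $E_2$, with coordinate projections $P_{k,i}$ of norm at most $4$.
\item $U_{k,0}$ is spanned by a unit vector $y_k$.
\item For $i\ge1$, $U_{k,i}$ has a basis $(y_{k,i,j})_{j\le n_k}$ with $\frac12\|a\|_p\le\|\sum_ja_jy_{k,i,j}\|\le\|a\|_p$.
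\end{itemize}
The seminorm $\nu_{k,i}(x):=\inf_{y\in E_2}(\|P_{k,i}y\|+4\|x-y\|)$ on $E$ is 4-Lipschitz, and it equals $\|P_{k,i}x\|$ on $E_2$.

\emph{Step 2: The coefficient.} For $i\ge1$ put
\[
\alpha_{k,i}(x):=\min\Big\{\delta_k,\Big(\nu_{k+1,i-1}(x)-\sup_{l\ne i-1}\nu_{k+1,l}(x)\Big)^+\Big\}.
\]
For given $k$ and $x$, at most one of these numbers is nonzero. Therefore
\[
\sum_i|\alpha_{k,i}(x)-\alpha_{k,i}(y)|\le16\|x-y\| .
\]
Stage $k\ge2$ is now the interval $[2\cdot2^{-k},4\cdot2^{-k}]$. We divide its first half into $n_k$ steps $J_{k,j}$ of length $\delta_k$ and denote its second half by $J_k$. Let
\[
\Gamma(t,x):=\sum_{k\ge2}\Big[\sum_{j=1}^{n_k}\psi_{J_{k,j}}(t)\sum_{i\ge1}\alpha_{k,i}(x)\,y_{k,i,j}+2^{k/2}\sigma_k\,\psi_{J_k}(t)\,y_k\Big].
\]
Since $\sum_i\alpha_{k,i}\le\delta_k$ and $\sup_k2^{3k/2}\sigma_k<\infty$, the map $\Gamma:\R\times E\to E_2$ is bounded and Lipschitz continuous.

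\emph{Step 3: There is no solution.} Suppose that $X$ is a weak solution of \eqref{eq.time} with $X_0=0$. Testing against functionals, we see that $X$ stays in $E_2$ and that $P_{k,i}X$ changes only during stage $k$. In particular, $\alpha_{k,i}(X_t)$ has a constant value $a_{k,i}$ during stage $k$. The norms $m_{k,i}$ of $P_{k,i}X$ after stage $k$ are
\[
m_{k,0}=\sigma_k|\gamma_{J_k}|,\qquad m_{k,i}=a_{k,i}\sqrt{\delta_k}\,\Big\|\sum_j\gamma_{J_{k,j}}y_{k,i,j}\Big\|\quad(i\ge1).
\]
At most one $m_{k,i}$ with $i\ge1$ is nonzero. Their maximum $M_k$ is determined before the interval $J_k$, so it is independent of $\gamma_{J_k}$. Hence
\[
\P(|m_{k,0}-M_k|<\delta_{k-1})\le2k^{-2}.
\]
Note also that $\E|\gamma_1|^p\ge2/\pi$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost surely, for all large $k$,
\[
|m_{k,0}-M_k|\ge\delta_{k-1},\qquad|\gamma_{J_k}|\le k,\qquad\sum_j|\gamma_{J_{k,j}}|^p\ge n_k/2 .
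\]
The first inequality, used for $k+1$, shows that for large $k$ there is exactly one index $i_k\ge1$ with $a_{k,i_k}=\delta_k$. The other two then give, for large $k$,
\[
m_{k,i_k}\ge\tfrac14\delta_k^{3/2}n_k^{1/p}\ge\tfrac14\,2^{k/2}\delta_k>k\sigma_k\ge m_{k,0}.
\]
By the definition of $\alpha_{k-1,i}$, this means that $i_{k-1}=i_k+1$. So the positive integers $i_k$ are eventually strictly decreasing, which is impossible.
\end{proof}

The proof only involves arbitrarily small times, so there is no solution on any interval $[0,T]$ either.

\begin{rem}
Two questions are not settled here. We do not decide whether solutions always exist in a space which violates \eqref{eq.cond} but has every type $p<2$. Moreover, Theorem \ref{t.pos} does not cover unbounded $A$. For general semigroups a further obstacle appears even in Hilbert spaces, where stochastic convolutions need not have continuous paths \cite{vw}.
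\end{rem}

\section{Applications}\label{s.appl}

\subsection{Function spaces}
The spaces $L^p(0,1)$ with $2\le p<\infty$ are 2-smoothable. The spaces $\ell^p$ and $L^p(0,1)$ with $1\le p<2$, as well as $c_0$ and $C[0,1]$, fail some type less than 2. By Theorems \ref{t.nonuniq} and \ref{t.nonex}, each of them carries a Lipschitz equation with several solutions and a Lipschitz equation with none. Among them are the uniformly convex UMD spaces $L^p(0,1)$, $1<p<2$. By the proof of Corollary \ref{c.cotype}, uniqueness also fails in every space which is not superreflexive.

The transition takes place on a logarithmic scale near $L^2$. For $a\ge0$ put
\[
\Psi(t):=\int_0^ts\,\log^{-a}(e^{a+1}+s)\,ds .
\]
The function $\Psi$ is convex, $\Psi(\sqrt t)$ is concave, and $\Psi(t)$ is comparable to $t^2\log^{-a}(e+t)$. The associated Orlicz space on $(0,1)$ is the Zygmund space $L^2(\log L)^{-a}$.

\begin{thm}
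For $E=L^2(\log L)^{-a}$ and $n\ge2$, the number $T_n(E)^2$ is comparable to $(\log n)^a$. Thus the equivalent statements of Theorem \ref{t.main} hold if and only if $a\le1$. For $a>0$, the space does not have type 2.
\end{thm}

\begin{proof}
Let $f_1,\dots,f_n$ be the normalized indicators of disjoint sets of measure $1/n$. Then $\|\sum_jr_jf_j\|=\Psi^{-1}(n)/\Psi^{-1}(1)$, which is comparable to $\lambda:=\sqrt n(\log n)^{a/2}$. This proves the lower bound and the last assertion.

For the upper bound, let $(v_j)$ be a strategy and $f:=\sum_jr_jv_j$. We use the Burkholder--Davis--Gundy inequality for $\Psi$ \cite{bdg} at each point of $(0,1)$, and then the subadditivity of $\Psi(\sqrt t)$. This gives
\[
\E\int_0^1\Psi(|f|/\lambda)\le C\sum_j\E\int_0^1\Psi(|v_j|/\lambda)\le C'n\lambda^{-2}\log^a(e+\lambda)\le C''.
\]
Here we used that $\Psi(t/\lambda)\le C\lambda^{-2}\log^a(e+\lambda)\Psi(t)$ and $\int_0^1\Psi(|v_j|)\le1$. Since $\|f\|\le\lambda(1+\int_0^1\Psi(|f|/\lambda))$, we obtain $S_n\le C(\log n)^{a/2}$. Lemma \ref{l.renorm} finishes the proof.
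\end{proof}

\subsection{Stochastic heat equations}
Our counterexamples can be placed in any subspace with the required geometry. This allows us to transfer them to parabolic equations.

\begin{thm}
Let $E=L^p(\R^d)$ with $1\le p<2$, or $E=C_0(\R^d)$. There are a continuous affine map $F:E\to E$ and a bounded Lipschitz map $G:E\to E$ such that
\[
dX=[\Delta X+F(X)]\,dt+G(X)\,dw,\qquad X_0=0,
\]
has no weak solution. For another such pair $F,G$, it has weak solutions with different laws.
\end{thm}

\begin{proof}
Let $E_1$ be the closed subspace of functions whose Fourier transform is supported in the closed unit ball $B$. Distant translates of a fixed element of $E_1$ span almost isometric copies of $\ell_p^n$, respectively $\ell_\infty^n$. So Theorems \ref{t.nonuniq} and \ref{t.nonex} both apply to $E_1$. Let $u$ and $G$ be given by either of them.

Let $\Pi$ be a Fourier multiplier whose symbol is real, even, smooth, compactly supported and equal to $1$ near $B$. Then $\Delta\Pi$ is bounded on $E$, and we put $F(x):=u-\Delta\Pi x$. It suffices to show that $[\Delta,F,G]$ and $[0,u,G]$ have the same weak solutions starting at $0$.

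A solution of $[0,u,G]$ stays in $E_1$, where $\Delta=\Delta\Pi$. Hence it solves $[\Delta,F,G]$.

Conversely, let $X$ solve $[\Delta,F,G]$, and let $\varphi$ be a Schwartz function whose Fourier transform has compact support disjoint from $B$. With $Q:=\Delta(I-\Pi)$ we have
\[
\dual{X_t}{\varphi}=\int_0^t\dual{X_s}{Q\varphi}\,ds .
\]
The functions $Q^l\varphi$ are of the same kind. On them, $Q$ acts as convolution with one fixed Schwartz function, so their norms in $E^*$ grow at most exponentially in $l$. Iterating the identity gives $\dual{X_t}{\varphi}=0$. Thus $X$ stays in $E_1$. For $x^*\in E^*$, the functional $\Pi^*x^*$ belongs to $D(\Delta^*)$ and agrees with $x^*$ on $E_1$. Testing against it shows that $X$ solves $[0,u,G]$.
\end{proof}

The coefficients in this theorem are not composition operators. For composition operators, a pointwise Lipschitz bound carries more information than a Lipschitz bound in the norm of $E$. The theorem shows that some additional information of this kind, such as the randomized Lipschitz condition of \cite{nvw}, is indispensable.

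\end{document}
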